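\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PT}{\mathcal{P}_T}
\newcommand{\PS}{\mathcal{P}_S}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ein}{\mathrm{in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Poincar\'e maps that cannot be continued along any ray}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a nonempty open set of polynomial vector fields on $\C^2$, each of which has a hyperbolic limit cycle whose Poincar\'e map, taken on a fixed line, cannot be analytically continued along any ray issuing from its fixed point. This gives a negative answer to Ilyashenko's question on the continuation of holonomy maps of generic polynomial foliations along generic rays.
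\end{abstract}

\maketitle

\section{Introduction and statement of the main theorem}

A holonomy map of a polynomial foliation of $\C^2$ is a germ of holomorphic function between two transversals. When the transversals are lines, one may ask how far this germ extends. The question goes back to Painlev\'e, and it is tied to the Petrovskii--Landis approach to Hilbert's sixteenth problem \cite{Il02,Il06}.

The inverse of a meromorphic function on $\C$ can be continued along almost every ray, by the star theorem of Gross \cite{Gross}. Ilyashenko asked whether the holonomy maps of a generic polynomial vector field behave in the same way: \emph{can they be continued along most rays issuing from the base point?} See \cite[Problem 8.8]{Il02} and \cite{Il08}, and the accounts in \cite[Question 1.2]{Hussenot} and \cite{AH}. Loray \cite{Loray} conjectured that their singularities are even countable.

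Calsamiglia, Deroin, Frankel and Guillot \cite{CDFG} disproved Loray's conjecture. They found holonomy maps with a natural boundary, but only for special foliations. In the generic case they obtained Cantor sets of singularities, and even open sets of singularities. This does not decide Ilyashenko's question, because a point is called singular as soon as \emph{one} path leading to it is obstructed. Indeed, Hussenot \cite{Hussenot} and S.~Alvarez and Hussenot \cite{AH} showed, for classes of Riccati foliations, that germs which are singular everywhere can still be continued along almost every Brownian path. To our knowledge, the question about rays has remained open for generic foliations.

We show that the answer is negative, and that the set of good rays can be empty for an open set of vector fields. We use a generous notion of continuation. A germ $h$ \emph{continues along a path} if the path lifts continuously to the Riemann surface of $h$, with its poles and algebraic branch points included.

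\begin{maintheorem}
Let $L$ be the line $\{y=0\}$ in the plane $\C^2$ with coordinates $(t,y)$. There are $d_0\in\mathbf N$ and $r,\delta>0$ with the following property. For every $d\geq d_0$, there is a nonempty open set of polynomial vector fields of degree at most $d$, each of which has a hyperbolic limit cycle that meets $L$ transversally at a point $t_*$, and whose Poincar\'e map
\[ h:(L,t_*)\to(L,t_*) \]
continues along no segment of length $r$ issuing from $t_*$.

More generally, consider a $C^1$ path of length $r$ issuing from $t_*$ whose direction stays within $\delta$ of a constant. Every maximal continuation of $h$ along this path stops before the end, at a point where $h$ has no limit.

The same holds for a nonempty open set of foliations of degree $d$ of $\mathbf P^2_\C$.
\end{maintheorem}

Our construction loosely resembles the argument by which A.~Alvarez and Deroin \cite{AD} proved the structural stability of the Jouanolou foliation of degree $2$. They follow the real gradient lines, inside the leaves, of the logarithm of a norm. The transverse derivative of the holonomy along these lines is governed by the growth of the norm. The lines therefore form a hyperbolic real flow, whose features survive perturbation. In their example, the gradient line joining a point to a fixed transversal becomes infinitely long when the point tends to the Julia set. We borrow this last picture, with the line $L$ as the transversal. We arrange that every ray is led to a point where the gradient line becomes infinitely long.

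Three other ideas are borrowed. The description of a holonomy map as the inverse of a developing map is that of \cite{CDFG}. A hyperbolic set that robustly catches an open family of curves is in the spirit of the blenders of Bonatti and D\'\i az \cite{BD}, and Runge approximation was used to make such robust phenomena polynomial by Buzzard \cite{Buzzard}. Finally, the recursion \eqref{eq:recursion} is a variant of the second order sigma-delta scheme of signal processing \cite{DD,Yilmaz}. Apart from standard facts on differential equations, the only result we use without proof is Mergelyan's theorem.

\section{Strategy for proving the theorem}

We work with equations $dy/dt=F(t,y)$. The holonomy from a vertical line to $L$ is the inverse of a multivalued \emph{developing map} $D$ defined on a part of $L$. Continuing the holonomy along a curve amounts to lifting the curve by $D$. We must therefore force the lift of every ray to wander forever in a compact part of $L$.

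We start from a linear equation whose gradient lines lie over a graph $\Gamma$ with two loops (\S\ref{s:model}). A horizontal segment of finite length lifts to a path that runs around the loops infinitely many times. This is very unstable. Each turn magnifies the distance from the curve to the real axis, and the smallest rotation in the holonomy of the loops eventually changes the slope of the curve.

The remedy is a feedback. At one vertex of $\Gamma$, the map $D$ has a critical point. The lift takes one loop or the other according to whether the curve passes above or below the critical value. We perturb the equation so that each loop corrects the height and the slope of the curve in the appropriate direction. This is expressed by the following open condition.

\medskip
\noindent\underline{Property $\PT$} (Definition \ref{d:PT}): \emph{the holonomies of the two loops and the critical values of $D$ are close to prescribed ones.}
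\medskip

Under $\PT$, all curves that are close enough to the positive real axis are trapped (Proposition \ref{p:trap}). To catch all directions we use $N$ rotated copies of the trap, with $N$ large. They are attached to a small disc that distributes the rays among them.

\medskip
\noindent\underline{Property $\PS$} (Definition \ref{d:PS}): \emph{near the origin, $D$ is close to a rescaling of $\tau-\tau^{N+1}/(N+1)$.}
\medskip

Under $\PS$, each ray is sent to a trap that points in nearly the same direction (Proposition \ref{p:sort}). In \S\ref{s:proof} we assemble these pieces, add a loop that creates the limit cycle, and approximate the result by a polynomial vector field.

\section{Notation}

\begin{itemize}
\item $\lambda=99/100$ and $\beta=\lambda/(10(1-\lambda))$.
\item $\Delta=\{|z-1|\leq\lambda^{-1/3}\}$ and $\Delta'=\{|z-1|\leq\lambda^{-1/4}\}$.
\item $\sigma\in\{+1,-1\}$ is a sign, also written $\pm$.
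\item $m$ is the independent variable of a single trap, and $t$ is that of the final equation.
\item $\Gamma$ is the graph with edges $e_\ein,e_+,e_-,e_0$ (\S\ref{ss:model}).
\item $G_\ein,G_\pm$ are holonomy maps, $D_\ein,D_\pm,D_1$ are developing maps, and $p,p_\pm$ are critical values (\S\ref{ss:vertex}).
\item $\theta_k=(2k+1)\pi/N$ and $\nu_k=e^{i\theta_k}$, so that $\nu_k^N=-1$.
\end{itemize}
All the solutions that we consider stay in $\{|y|\leq10\}$. All $C^1$ curves have nonvanishing derivative.

We use Mergelyan's theorem in the following form \cite[Ch.~II, \S10]{Gamelin}. If the complement of a compact set $E\subset\C$ has finitely many components, then every function continuous on $E$ and holomorphic in its interior is a uniform limit of rational functions without poles on $E$.

\section{The model foliation and its gradient lines}\label{s:model}

\subsection{Developing maps}

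Consider an equation $dy/dt=F(t,y)$ and a path $\alpha$ in the $t$-plane. We denote by $\Hol_\alpha$ the map that sends the value of a solution at the end of $\alpha$ to its value at the origin of $\alpha$. It is holomorphic and injective. It depends continuously on $F$ for the uniform norm, and even for the $L^1$ norm along $\alpha$ of $\sup_y|F|$.

Fix the origin of $\alpha$ and let its endpoint $t$ vary. The \emph{developing map} is $D(t)=\Hol_\alpha(0)$. Since $\Hol_\alpha(y(t))$ is constant for every solution $y(t)$,
\begin{equation}\label{eq:derivative}
D'(t)=-F(t,0)\,\Hol_\alpha'(0).
\end{equation}
The holonomy from the vertical line over the origin of $\alpha$ to $L$ is the inverse of $D$.

A \emph{lift} of a curve $\gamma$ is a continuous path $t(s)$ such that $D(t(s))=\gamma(s)$, where $D$ is continued analytically along $t(s)$. Lifts may pass through critical points of $D$, and are then not unique. A lift can always be prolonged as long as it stays in a compact part of the domain of $D$. By the identity principle, within this domain the lifts of $\gamma$ are exactly the continuations of $D^{-1}$ along $\gamma$.

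\subsection{The model}\label{ss:model}

On the $m$-plane, consider the rational form
\[
\omega=c(m)\,dm=\frac{2\log\lambda}{\pi}\,\frac{u\,du}{1+u^4},\qquad u=\frac{m-1}{3-m}.
\]
Let $\Gamma$ be the union of the following oriented edges:
\begin{itemize}
\item the segment $e_\ein$ from $0$ to $1$;
\item the lower half $e_+$ and the upper half $e_-$ of the circle $|m-2|=1$, both from $1$ to $3$;
\item the segment $e_0$ from $3$ to $1$.
\end{itemize}
In the coordinate $u$, these edges lie on the real and imaginary axes. The form $\omega$ has no pole on $\Gamma$, has simple zeros at $1$ and $3$, and is positive along the interior of each edge. Moreover $c(0)>0$ and
\[
\int_{e_+}\omega=\int_{e_-}\omega=\int_{e_0}\omega=-\tfrac12\log\lambda,\qquad \int_{e_\ein}\omega=-\log\lambda_0,
\]
where $\lambda_0=\lambda^{\arctan(1/9)/\pi}$ lies in $(\lambda^{1/4},1)$.

The model equation is
\begin{equation}\label{eq:model}
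dy=(y-1)\,\omega .
\end{equation}
Along its leaves we have $d\log(1-y)=\omega$. The lifts of the edges to the leaves are therefore gradient lines of $\log|1-y|$. If $x$ denotes the integral of $\omega$ along a path, then $1-y$ is multiplied by $e^x$ along this path, and so are transverse distances. As in \cite{AD}, transverse expansion is measured by the growth of the function whose gradient we follow. In particular the model developing map is
\[ D=1-e^{-x}. \]
It sends any chain of consecutive edges increasingly onto a real segment.

\subsection{Passing through a vertex}\label{ss:vertex}

Take a small number $m_1>0$ and set
\[ \Sigma=\{0\}\cup\{0<|m|\leq2m_1,\ |\arg m|\leq1\}. \]
We require that the model developing map based at $0$ be injective on $\{|m|\leq 2m_1\}$, and that $2c(0)m_1<1$. Let $\mathcal K$ be the union of $\Sigma$ and of a thin compact neighbourhood of $\Gamma\setminus[0,m_1)$ with piecewise smooth boundary. It contains no pole of $\omega$ and meets $(-\infty,0]$ only at $0$.

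For an equation over $\mathcal K$ close to \eqref{eq:model}, we define the following maps.
\begin{itemize}
\item $G_\ein=\Hol_{e_\ein}$ and $G_\sigma=\Hol_{e_\sigma e_0}$, on $\Delta$. For the model they are $\lambda_0z+1-\lambda_0$ and $\lambda z+1-\lambda$.
\item $D_\ein$ is the developing map based at $0$. It is defined on $\Sigma$ and on a neighbourhood of $[m_1,1]$.
\item $D_1$ is the developing map based at $1$, on a small disc $U$ around $1$.
\item $D_\sigma$ is the developing map based at $1$, along the path $e_\sigma e_0$. Its domain is a neighbourhood of this path, unfolded so as to be simply connected. It contains two copies of $U$.
\end{itemize}
On $U$ we have $D_\ein=G_\ein\circ D_1$. We have $D_\sigma=D_1$ on the first copy of $U$, and $D_\sigma=G_\sigma\circ D_1$ on the second. These identities give the analytic continuation of $D_\ein$ along every oriented path in $\Gamma$.

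Each of these developing maps has exactly one critical point near each vertex $1$ or $3$ of its domain, and this point is simple. Let $p$ be the critical value of $D_1$, and let $p_\sigma$ be the critical value of $D_\sigma$ near the vertex $3$. For the model, $p=0$ and $p_\sigma=1-\sqrt\lambda$.

\begin{lemma}\label{l:turn}
There is $\delta_*>0$ with the following property. Assume that $D_\ein$ and $D_\pm$ are uniformly $\delta_*$-close to those of the model. Let $\gamma$ be a graph over a real interval, contained in $\{|\Im z|<\delta_*\}$ and travelled from left to right. A lift of $\gamma$ that is near an edge follows this edge up to its final vertex. There it turns left if $\gamma$ passes above the critical value, and right if $\gamma$ passes below. If $\gamma$ passes through the critical value, the lift does one or the other.
\end{lemma}

\begin{proof}
Outside small discs around the vertices, the model developing map is a local biholomorphism that sends the edges into $\R$. This gives the first assertion.

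On the disc around a vertex, the developing map can be written $v+\xi^2$, where $v$ is the critical value and $\xi$ is a coordinate close to the corresponding coordinate of the model. In the model, the two incoming trajectories are the imaginary half-axes and the two outgoing ones are the real half-axes. Suppose that $\gamma$ passes above $v$. Then $\arg(\gamma-v)$ decreases by about $\pi$ in total, so $\arg\xi$ decreases by about $\pi/2$. This is a left turn. The other cases are similar.
\end{proof}

The turns that matter are the following.
\begin{itemize}
\item Arriving at $1$ along $e_0$, a left turn leads to $e_+$ and a right turn to $e_-$.
\item Arriving at $1$ along $e_\ein$, either turn leads to one of $e_\pm$.
\item Arriving at $3$, the edge $e_0$ is reached by a left turn from $e_+$ and by a right turn from $e_-$.
\end{itemize}

\section{Construction of a trap}

\subsection{The property $\PT$}

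Let $\eta>0$ and $\eps>0$ satisfy $\eps\leq\eta$ and $10^3\eps<\delta_*$.

\begin{definition}\label{d:PT}
An equation over $\mathcal K$ has property $\PT$, with constants $(\eta,\eps)$, if its developing maps satisfy the hypothesis of Lemma \ref{l:turn} and if, for both signs $\sigma$ and all $z\in\Delta$,
\begin{gather}
|G_\sigma(z)-(\lambda z+1-\lambda)-i\sigma\eps(1+\beta z)|<\eta\eps,\label{eq:T1}\\
|G_\ein(z)-(\lambda_0z+1-\lambda_0)|<\eta\eps,\label{eq:T2}\\
|p|<\eta\eps,\qquad |p_\sigma-(1-\sqrt\lambda)+4i\sigma\eps|<\eta\eps.\label{eq:T3}
\end{gather}
\end{definition}

This is an open condition on finitely many holonomy maps and developing maps.

\begin{lemma}\label{l:existence}
For every $\eta>0$ there are a set $\mathcal K$ as above and a function $P(m,y)$, polynomial in $y$ and rational in $m$ without poles on $\mathcal K$, such that $P(0,y)=0$ and such that
\begin{equation}\label{eq:trap}
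\frac{dy}{dm}=f(m,y):=(y-1)\,c(m)+\eps P(m,y)
\end{equation}
has property $\PT$ for all small $\eps>0$.
\end{lemma}

\begin{proof}
Put $z_*=1-\lambda^{-1/2}$, a point outside $\Delta$. For an integer $q\geq2$, consider the polynomial
\[
g(z)=1+\beta z-(5+\beta z_*)\bigl(\sqrt\lambda\,(1-z)\bigr)^q .
\]
It satisfies $g(z_*)=-4$. On $\Delta$, its last term is at most $5\lambda^{q/6}$ in modulus. Fix $q$ so that $5\lambda^{q/6}<\eta/2$, and define constants $C_j$ by
\[
i\,g(z)=-\sum_{j\in\{0,1,q\}}C_j\,\bigl(\lambda(1-z)\bigr)^j .
\]

On each edge, let $x$ be the integral of $\omega$ from the origin of that edge. Choose rational functions $P_j$ without poles on $\Gamma$ such that $P_j(0)=0$ and
\begin{gather*}
\int_{e_\sigma}e^{(j-1)x}P_j\,dm=\sigma C_j,\\
\int_{e_0}e^{(j-1)x}P_j\,dm=\int_{e_\ein}e^{(j-1)x}P_j\,dm=0 .
\end{gather*}
This is possible because these five linear forms are independent on the continuous functions on $\Gamma$, and rational functions are dense in that space. Set $P=\sum_jP_j(m)(1-y)^j$, and take $\mathcal K$ thin enough to avoid its poles.

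We compute the first variation in $\eps$. Along a path, let $x$ now be the integral of $\omega$ from the origin of the path, and put $I=1-(1-y)e^{-x}$. Along solutions of \eqref{eq:trap} we have $dI=\eps e^{-x}P\,dm$, and $I=y$ at the origin. Hence the first variation of a holonomy map is $-\int e^{-x}P\,dm$, the integral being taken along the model solution with the same final value.

For $G_\sigma(z)$, this solution is $1-y=\lambda(1-z)e^x$. The edge $e_0$ contributes nothing, so the variation is
\[ -\sigma\sum_jC_j\bigl(\lambda(1-z)\bigr)^j=i\sigma g(z). \]
In the same way, the variation of $G_\ein$ is zero.

The first variation of a nondegenerate critical value is the variation of the function at the unperturbed critical point. Since $D_1(1)=0$ for all $\eps$, we get $p=O(\eps^2)$. For $D_\sigma$ at the vertex $3$, the model solution over $e_\sigma$ is $1-y=\sqrt\lambda\,e^x$. So the variation of $p_\sigma$ is
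\[ -\sigma\sum_jC_j\lambda^{j/2}=i\sigma g(z_*)=-4i\sigma . \]
The remainders are $O(\eps^2)$ with $P$ fixed, and the lemma follows.
\end{proof}

The term of degree $q$ allows us to move the critical values $p_\pm$ while leaving the maps $G_\pm$ almost affine on $\Delta$.

\subsection{Nearly horizontal curves are trapped}

\begin{proposition}\label{p:trap}
There is an absolute constant $\eta>0$ with the following property. Consider an equation satisfying $\PT$, and a $C^1$ curve $\gamma$ of length at least $3$ with
\[ |\gamma(0)|<\eta\eps,\qquad|\arg\gamma'|<\eta\eps . \]
Suppose that a lift of $\gamma$ by $D_\ein$ passes through a point of $\Sigma$ with $|m|=m_1$. Then, however it is prolonged, this lift runs around the loops $e_\pm e_0$ infinitely many times before $\gamma$ ends. In particular, there is an interior time at which it has no limit.
\end{proposition}

\begin{proof}
All the constants implied by $O(\cdot)$ in this proof are absolute.

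\smallskip
\emph{Distortion.} By \eqref{eq:T1}, \eqref{eq:T2} and Cauchy's estimates, the following hold on $\Delta'$ when $\eta$ is small:
\begin{gather*}
G_\sigma(\Delta')\subset\Delta',\qquad |G_\sigma'|\leq0.995,\qquad \arg G_\sigma'=\sigma\eps\beta/\lambda+O(\eta\eps),\\
G_\sigma''/G_\sigma'=O(\eta\eps),\qquad G_\ein''/G_\ein'=O(\eta\eps).
\end{gather*}
For signs $\sigma_0,\dots,\sigma_{n-1}$, put
\[ \Phi_n=G_\ein\circ G_{\sigma_0}\circ\dots\circ G_{\sigma_{n-1}}. \]
The chain rule and a geometric series give $\Phi_n''/\Phi_n'=O(\eta\eps)$ on $\Delta'$, uniformly in $n$. So the oscillation of $\arg\Phi_n'$ on $\Delta'$ is $O(\eta\eps)$. Consequently, on any interval where $\gamma_n=\Phi_n^{-1}\circ\gamma$ stays in $\Delta'$,
\begin{equation}\label{eq:straight}
\text{the oscillation of $\arg\gamma_n'$ is $O(\eta\eps)$.}
\end{equation}
All the sets $\Phi_n(\Delta')$ lie in $\{|z-1|<1.01\}$, and $\gamma$ ends outside this disc. Hence $\gamma_n$ always reaches the boundary of $\Delta'$ before $\gamma$ ends.

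\smallskip
\emph{The induction hypothesis.} Suppose that the lift has gone around $n$ loops, with signs $\sigma_0,\dots,\sigma_{n-1}$, and has entered $U$. There it is a lift of $\gamma_n$ by $D_1$. Let $s_n$ be the time at which $\Re\gamma_n=\Re p$, and let $e_{\sigma_n}$ be the edge along which the lift leaves $U$. We record the height and the slope of the curve by
\begin{gather*}
Y_n=\frac{\Im(\gamma_n(s_n)-p)}{\eps},\qquad T_n=\frac{(1-\lambda)\arg\gamma_n'(s_n)}{\eps},\\
Z_n=T_n-\frac{Y_n}{10}.
\end{gather*}
We prove by induction that this situation occurs for every $n$, with
\begin{equation}\label{eq:box}
|Y_n|\leq2,\qquad|Z_n|\leq\tfrac12,\qquad\sigma_nY_n\geq-\tfrac1{10}.
\end{equation}

For $n=0$, the given point of $\Sigma$ is close to $e_\ein$, because $\gamma$ is close to $\R$ and the model developing map is injective on $\{|m|\leq2m_1\}$ and real on the real axis. By Lemma \ref{l:turn}, the lift follows $e_\ein$ and leaves $U$ along one of $e_\pm$. Since $\lambda_0>\lambda^{1/4}$, the point $\gamma(0)$ lies in $G_\ein(\Delta')$. By \eqref{eq:T2} and \eqref{eq:T3}, both $Y_0$ and $T_0$ are $O(\eta)$. So \eqref{eq:box} holds, whatever the sign $\sigma_0$.

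\smallskip
\emph{One turn.} Assume \eqref{eq:box}, and write $\sigma=\sigma_n$. Then $|T_n|\leq0.7$. By \eqref{eq:straight}, the curve $\gamma_n$ crosses $\Delta'$ as a graph over the real axis, with
\begin{equation}\label{eq:graph}
\Im\gamma_n=\eps\Bigl(Y_n+T_n\,\frac{\Re\gamma_n}{1-\lambda}\Bigr)+O(\eta\eps).
\end{equation}
In particular $|\Im\gamma_n|<10^3\eps$, so Lemma \ref{l:turn} applies. Moreover $|\Im\gamma_n|<3\eps$ as long as $0\leq\Re\gamma_n\leq1-\lambda$.

By \eqref{eq:T3}, the curve $\gamma_n$ passes above $p_+$ and below $p_-$. So at the vertex $3$ the lift turns left if $\sigma=+1$, and right if $\sigma=-1$. In both cases it continues along $e_0$ and returns to $U$. There it is a lift of $\gamma_{n+1}=G_\sigma^{-1}\circ\gamma_n$ by $D_1$. Lemma \ref{l:turn} then gives $\sigma_{n+1}Y_{n+1}\geq0$.

\smallskip
\emph{The recursion.} By \eqref{eq:T1} and \eqref{eq:graph}, we have $Y_{n+1}=O(1)$. Also $\gamma_{n+1}(s_{n+1})=i\eps Y_{n+1}+O(\eta\eps)$. Applying $G_\sigma$ and using $\eps\leq\eta$, we obtain
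\[
\gamma_n(s_{n+1})=1-\lambda+i\eps(\lambda Y_{n+1}+\sigma)+O(\eta\eps).
\]
We compare this with \eqref{eq:graph}. For the slopes, we use \eqref{eq:straight}, the estimate for $\arg G_\sigma'$, and the identity $(1-\lambda)\beta/\lambda=1/10$. The result is
\begin{equation}\label{eq:recursion}
Y_{n+1}=\frac{Y_n+T_n-\sigma}{\lambda}+O(\eta),\qquad T_{n+1}=T_n-\frac{\sigma}{10}+O(\eta).
\end{equation}

Put $W=Y_n+T_n-\sigma=1.1\,Y_n+Z_n-\sigma$. By \eqref{eq:box} we have $-1.61\leq\sigma W\leq1.7$. Hence $|Y_{n+1}|\leq1.72+O(\eta)$. Next,
\[
Z_{n+1}=0.9\,Z_n-0.01\,Y_n-\frac W{10}\Bigl(\frac1\lambda-1\Bigr)+O(\eta),
\]
so that $|Z_{n+1}|\leq0.472+O(\eta)$. If $\eta$ is small enough, \eqref{eq:box} holds at step $n+1$.

\smallskip
The times $s_n$ increase, and $|\gamma(s_n)-1|<1.01$. So they converge to an interior time $s_*$. Between $s_n$ and $s_{n+1}$, the lift visits small neighbourhoods of both vertices $1$ and $3$. It therefore has no limit at $s_*$.
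\end{proof}

\section{Sorting the directions}

Let $N\geq20$. Using the principal root, we embed $N$ copies of $\mathcal K$ in the $t$-plane:
\[
\mathcal K_k=\{\nu_k\,m^{1/(N+1)}:m\in\mathcal K\},\qquad k=0,\dots,N-1 .
\]
We call them the \emph{arms}, and we write $\Sigma_k\subset\mathcal K_k$ for the copy of $\Sigma$. Apart from the origin, $\mathcal K_k$ lies in the sector $|\arg t-\theta_k|<\pi/(N+1)$. So the arms meet only at $0$, and they avoid an open sector around the positive real axis. On $\mathcal K_k$ we have
\begin{equation}\label{eq:arm}
m=(t/\nu_k)^{N+1},\qquad\nu_km=-t^{N+1}.
\end{equation}

We first study the polynomial
\[ Q(\tau)=\tau-\frac{\tau^{N+1}}{N+1}. \]

\begin{lemma}\label{l:sort}
There is $\delta_1\in(0,10^{-2})$, depending only on $N$, with the following property. Let $\widetilde Q$ be holomorphic and $\delta_1$-close to $Q$ on $\{|\tau|\leq4\}$. Let $\gamma$ be a $C^1$ curve with $|\gamma(0)|<\delta_1$ and $|\arg\gamma'-\theta|<\delta_1$. Consider a lift of $\gamma$ by $\widetilde Q$ that starts in $\{|\tau|<\delta_1\}$, and let $\tau$ be the first point at which it meets the circle $|\tau|=3$. Then, for some $k$,
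\[ |\theta-\theta_k|<2\pi/N,\qquad(N+1)\,|\arg\tau-\theta_k|<1/2 . \]
Here angles are compared modulo $2\pi$.
\end{lemma}

\begin{proof}
First suppose that $\widetilde Q=Q$, that $\gamma(s)=se^{i\theta}$, and that the lift starts at $0$. The closed sectors $\{|\arg\tau-\theta_k|\leq\pi/N\}$ are bounded by the half-lines $\zeta\R_+$, where $\zeta^N=1$. The polynomial $Q$ maps $\zeta\R_+$ onto $\zeta\cdot(-\infty,N/(N+1)]$.

If $|\theta-\theta_k|<\pi/N$, the lift enters the $k$-th sector and can never meet its boundary again. If $e^{i\theta}$ is an $N$-th root of unity $\zeta$, the lift follows $[0,\zeta]$ up to the critical point $\zeta$. It then enters one of the two adjacent sectors and cannot meet its boundary again. In all cases, the lift stays in a closed sector whose index $k$ satisfies $|\theta-\theta_k|\leq\pi/N$.

Now write
\[
Q(\tau)=\frac{\nu_k}{N+1}\Bigl(\frac{\tau}{\nu_k}\Bigr)^{N+1}\bigl(1-(N+1)\tau^{-N}\bigr).
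\]
At a point of the lift with $|\tau|=3$, the number $(N+1)(\arg\tau-\theta_k)$ is congruent modulo $2\pi$ to $\theta-\theta_k$, up to an error smaller than $10^{-2}$. Its modulus is at most $\pi+\pi/N$. It is therefore smaller than $1/2$ in modulus.

The general case follows by compactness. Take a sequence of counterexamples with $\delta_1\to0$. Parametrize the curves by arc length, and stop them when their lifts reach $|\tau|=3$. As $\widetilde Q\to Q$, the preimages of small discs have uniformly small components in $\{|\tau|\leq3\}$. The lifts are therefore equicontinuous. A subsequence converges to a lift by $Q$ of a ray, starting at $0$ and ending on $|\tau|=3$. The strict inequalities just proved for this limit give a contradiction.
\end{proof}

Let $\rho>0$ be so small that $(4\rho)^{N+1}<m_1$ and $\kappa:=(N+1)c(0)\rho^{N+1}\leq1$. Consider an equation defined over the disc $\{|t|\leq4\rho\}$ and over the sectors $\Sigma_k$. Let $D$ be its developing map based at $0$, computed along segments.

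\begin{definition}\label{d:PS}
The equation has property $\PS$ if
\begin{align}
|D(\rho\tau)/\kappa-Q(\tau)|&<\delta_1&&\text{for }|\tau|\leq4,\label{eq:S1}\\
|D(t)+c(0)t^{N+1}|&<\tfrac15c(0)|t|^{N+1}&&\text{for }t\in\textstyle\bigcup_k\Sigma_k,\ |t|\geq2\rho.\label{eq:S2}
\end{align}
\end{definition}

For fixed $\rho$, this is again an open condition.

\begin{proposition}\label{p:sort}
Assume $\PS$. Let $\gamma$ be a $C^1$ curve of length at least $3$, with $|\gamma(0)|<\delta_1\kappa$ and $|\arg\gamma'-\theta|<\delta_1$. Then every lift of $\gamma$ that starts in $\{|t|<\delta_1\rho\}$, once prolonged, reaches a point of some $\Sigma_k$ with $|m|=m_1$. Its index satisfies $|\theta-\theta_k|<2\pi/N$.
\end{proposition}

\begin{proof}
We have $|D|<1$ on $\{|t|\leq 3\rho\}$ and on the part of $\Sigma_k$ where $2\rho\leq|t|$ and $|m|\leq m_1$. So the lift must leave each of these regions. By \eqref{eq:S1} and Lemma \ref{l:sort}, it reaches $|t|=3\rho$ in a sector $\Sigma_k$ with $|\theta-\theta_k|<2\pi/N$. From that time on, $|\gamma|$ increases and $|\arg(\gamma/\nu_k)|<1/2$.

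As long as the lift stays in $\Sigma_k\cap\{|t|\geq2\rho\}$, equations \eqref{eq:arm} and \eqref{eq:S2} give
\[ \gamma/\nu_k=c(0)\,m\,(1+e),\qquad|e|<1/5 . \]
Hence $|\arg m|<1/2+\arcsin(1/5)<1$, and
\[ |m|\geq\tfrac23(3\rho)^{N+1}>(2\rho)^{N+1}. \]
So the lift can leave the region only through the arc $|m|=m_1$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Fix $\eta$ as in Proposition \ref{p:trap}. Then fix $\mathcal K$, $P$ and $\eps$ as in Lemma \ref{l:existence}. By taking first $m_1$ and then $\eps$ small, we may also assume that \eqref{eq:trap} satisfies
\begin{equation}\label{eq:sector}
\bigl|f(m,0)\,\Hol_{[0,m]}'(0)+c(0)\bigr|<c(0)/20\qquad(m\in\Sigma).
\end{equation}
Choose $N\geq20$ with $2\pi/N<\eta\eps/2$, and put $\delta_2=\min(\delta_1,\eta\eps/2)$.

\subsection{An equation with $N$ traps}

On the arm $\mathcal K_k$ we place the equation \eqref{eq:trap}, written in the variables $m$ and $y/\nu_k$. By \eqref{eq:arm}, it becomes
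\begin{equation}\label{eq:arms}
\frac{dy}{dt}=-(N+1)\,t^Nf(m,y/\nu_k)=t^NA_0(t)+\sum_{j=1}^qA_j(t)\,y^j .
\end{equation}
The functions $A_j$ are holomorphic in the interior of $\mathcal A=\bigcup_k\mathcal K_k$. They are continuous on $\mathcal A$, because on every arm they take the same values at the origin: $A_0(0)=(N+1)c(0)$, and $A_j(0)=0$ for $j\geq1$.

By Mergelyan's theorem, we can approximate them uniformly on $\mathcal A$ by rational functions $\widetilde A_j$, with $\widetilde A_0(0)=A_0(0)$. Consider the equation
\begin{equation}\label{eq:split}
\frac{dy}{dt}=(t^N-\rho^N)\,\widetilde A_0(t)+\sum_{j=1}^q\widetilde A_j(t)\,y^j .
\end{equation}
We say that an equation has property $\PT$ \emph{on the arm} $\mathcal K_k$ if its holonomy maps and developing maps, read in the variables $m$ and $y/\nu_k$, satisfy Definition \ref{d:PT}.

\begin{lemma}\label{l:both}
If the approximation is close enough, then for all small $\rho>0$ the equation \eqref{eq:split} has property $\PS$, and has property $\PT$ on every arm.
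\end{lemma}

\begin{proof}
Equation \eqref{eq:split} is uniformly close to \eqref{eq:arms} over $\mathcal A$, and $\PT$ is open. This proves the second assertion.

By \eqref{eq:derivative},
\[ D'(t)=-(t^N-\rho^N)\,\widetilde A_0(t)\,\Hol_{[0,t]}'(0). \]
As $\rho\to0$, the product of the last two factors tends to $(N+1)c(0)$, uniformly on $\{|t|\leq4\rho\}$. Since $D(0)=0$, this gives \eqref{eq:S1}.

On the sectors $\Sigma_k$, inequality \eqref{eq:sector} shows that the same product equals $(N+1)c(0)(1+e)$ with $|e|<1/10$. Integrating along $[0,t]$, we get, for $|t|\geq2\rho$,
\[
|D(t)+c(0)t^{N+1}|\leq c(0)|t|^{N+1}\Bigl(\frac1{10}+\frac{11}{10}\,\frac{N+1}{2^N}\Bigr).
\]
This gives \eqref{eq:S2}.
\end{proof}

Fix such functions $\widetilde A_j$. Let $\mathcal B=\{|t|\leq r_0\}$ be a disc that contains none of their poles. Let $S$ be the holonomy of \eqref{eq:split} from the vertical line over $0$ to the vertical line over $r_0$. As $r_0\to0$, the map $S$ tends to the identity, uniformly in $\rho\leq r_0$. We may therefore choose $r_0$ so that, for all such $\rho$, the map
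\[ J_\infty(z)=S^{-1}\bigl(S(0)+S'(0)z\bigr) \]
satisfies $|J_\infty'-1|<\delta_2/8$ on $\{|z|\leq5\}$. Then we fix $\rho<r_0/4$ as in Lemma \ref{l:both}.

\subsection{The limit cycle}

Let $C$ be a small circle, externally tangent to $\mathcal B$ at $r_0$ and disjoint from $\mathcal A$. Over $C$ we place the linear equation
\[ dy=(y-S(0))\,\alpha, \]
where $\alpha$ is a positive $1$-form on $C$ with integral $\log\Lambda$, and $\Lambda$ is large. Consider the loop that goes from $0$ to $r_0$, once around $C$, and back to $0$. Following solutions along this loop gives the map
\[ H(z)=S^{-1}\bigl(S(0)+\Lambda(S(z)-S(0))\bigr). \]
It has a fixed point at $z_0=0$, with multiplier $\Lambda$.

We have $D'(0)=\rho^NA_0(0)\neq0$. So $L$ is transverse to the foliation at the point $t_*=0$, where $D(t_*)=z_0$. The germ
\[ h=D^{-1}\circ H\circ D \]
is the Poincar\'e map on $L$ of a hyperbolic limit cycle through $t_*$.

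Put $\mu=\Lambda D'(0)$ and
\[ J(z)=H\bigl(D(t_*+z/\mu)\bigr). \]
As $\Lambda\to\infty$, the map $J$ tends to $J_\infty$ uniformly on $\{|z|\leq5\}$. For a large $\Lambda$, which we now fix, we therefore have
\begin{equation}\label{eq:J}
|t_*|<\delta_1\rho,\qquad|J(0)|<\delta_2\kappa,\qquad|J'-1|<\delta_2/4\ \text{ on }\{|z|\leq4\}.
\end{equation}
Under a small perturbation of the equation, the hyperbolic fixed point $z_0$ of $H$ persists, and so does $t_*=D^{-1}(z_0)$. Keeping $\mu$ fixed, the inequalities \eqref{eq:J} persist as well.

\subsection{An open set of polynomial vector fields}

Let $E=\mathcal A\cup\mathcal B\cup C$. Our equation is polynomial in $y$, and its coefficients are continuous on $E$ except at the point $r_0$. We modify them on a short arc of $C$ so as to make them continuous. This change is arbitrarily small in $L^1$, so it preserves \eqref{eq:J}.

A second application of Mergelyan's theorem gives an equation
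\[ \frac{dy}{dt}=\frac{R(t,y)}{R_0(t)}, \]
where $R$ and $R_0$ are polynomials and $R_0$ does not vanish on $E$. It has property $\PS$, has property $\PT$ on every arm, and satisfies \eqref{eq:J}. Set
\[ V_0=R_0\,\frac{\partial}{\partial t}+R\,\frac{\partial}{\partial y},\qquad d_0=\deg V_0 . \]

Every holomorphic vector field that is close enough to $V_0$ on the compact set $E\times\{|y|\leq10\}$ defines an equation with the same three properties. For $d\geq d_0$, these fields include a neighbourhood of $V_0$ in the space of polynomial vector fields of degree at most $d$.

They also include a nonempty open set of foliations of degree $d$ of $\mathbf P^2_\C$. Indeed, in the affine chart such foliations are given by the fields $V+g\,(t\partial_t+y\partial_y)$, with $\deg V\leq d$ and $g$ homogeneous of degree $d$. It suffices to take $V$ close to $V_0$ and $g$ small.

\subsection{Conclusion}

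Take one of these vector fields, and put $r=4/|\mu|$ and $\delta=\delta_2/4$. Let $a(s)$ be a $C^1$ path in $L$ of length $r$, issuing from $t_*$, whose direction stays within $\delta$ of a constant. Set
\[ \gamma(s)=J\bigl(\mu\,(a(s)-t_*)\bigr)=H\bigl(D(a(s))\bigr). \]
By \eqref{eq:J}, the curve $\gamma$ has length at least $3$, we have $|\gamma(0)|<\delta_2\kappa$, and $|\arg\gamma'-\theta|<\delta_2$ for some $\theta$.

The germ $h$ satisfies $D\circ h=H\circ D$. Hence the values taken by a continuation of $h$ along $a$ form a lift of $\gamma$ starting at $t_*$, and conversely. By Proposition \ref{p:sort}, such a lift reaches a point of some $\Sigma_k$ with $|m|=m_1$, where $|\theta-\theta_k|<\eta\eps/2$. The rotated curve $\gamma/\nu_k$ then satisfies
\[ |\gamma(0)/\nu_k|<\eta\eps,\qquad|\arg(\gamma'/\nu_k)|<\eta\eps . \]
Since $\PT$ holds on the arm $\mathcal K_k$, Proposition \ref{p:trap} applies. The lift is defined up to an interior time $s_*$, at which it has no limit. So $h$ does not continue up to $a(s_*)$. This proves the theorem. \qed

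\begin{corollary}
In the space of holomorphic vector fields on $\C^2$, with the topology of uniform convergence on compact sets, there is an open and dense set of fields having a hyperbolic limit cycle whose Poincar\'e map on $L$ continues along no ray from its fixed point.
\end{corollary}

\begin{proof}
Let $X$ be a polynomial vector field, and fix a bidisc centred at the origin. Translate $V_0$ in the $t$-direction, so that $E$ lies in a closed disc disjoint from the projection of the bidisc. Both fields are polynomial in $y$. Applying Runge's theorem to their coefficients, we get a field that is close to $X$ on the bidisc and close to the translate of $V_0$ on the translate of $E\times\{|y|\leq10\}$. This field has a neighbourhood on which the conclusion of the theorem holds.
\end{proof}

\begin{remark}
The map $D$ has only countably many critical values on the branches that we used. So along all but countably many rays, $h$ is holomorphic up to the point where it has no limit.
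\end{remark}

\begin{remark}
The degree $d_0$ comes from Mergelyan's theorem and we have not estimated it. The theorem says nothing about small degrees. Nor does it provide a natural boundary: a path that turns sharply enough can steer its lift out of the traps. We do not know whether natural boundaries occur for an open set of polynomial foliations.
\end{remark}

\end{document}
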